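\documentclass[final,3p,times]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}
\begin{frontmatter}
\title{A generalized Payne--Weinberger inequality and random frame completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Payne--Weinberger inequality bounds the spectral gap of a convex body in terms of its diameter alone. Inequalities of this kind are the reason that convex bodies can be sampled and measured in polynomial time. Complex frames with a given spectrum and given lengths inherit these algorithms, because eigensteps parametrize them by a convex polytope. No comparable parametrization is available for completions by operators of higher rank, and we show that none is needed. For every unitary representation of a compact connected Lie group, the uniform measure on the unit sphere, weighted by any log-concave function of the spectrum of the moment map, has spectral gap at least $1/240$ on invariant functions. This is a dimension-free quantitative form of Kirwan's connectedness theorem. From it we obtain algorithms which sample, and estimate the volume of, the frame completions, fusion frames, solutions of Horn's problem, or multipartite quantum states whose spectra are prescribed to within $\delta$. They run in time polynomial in the dimension and in $1/\delta$.
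\end{abstract}
\end{frontmatter}

\section{Introduction}

The Payne--Weinberger inequality~\cite{Bebendorf,PW} says that convex sets have no bottlenecks. If $\nu$ is the uniform probability measure on a convex body of diameter at most one, then every $C^1$ function $\varphi$ satisfies
\begin{equation}\label{eq.PW}
\Var_\nu(\varphi)\leq\frac1{\pi^2}\int\norm{\nabla\varphi}^2\,d\nu,
\end{equation}
whatever the dimension and however thin the body. Such estimates make random walks mix rapidly. They underlie the polynomial-time algorithms for sampling a convex body and estimating its volume~\cite{DFK}, and the extensions of these to log-concave densities~\cite{AK}. In this paper we prove an analogue of~\eqref{eq.PW} for a large class of nonconvex sets, namely those defined by prescribing spectra.

Our motivation comes from finite frame theory. The \textit{frame operator} of a sequence of vectors in $\bbC^M$ is $\Phi\Phi^*$, where $\Phi$ is the matrix having these vectors as its columns. Suppose that the columns are divided into blocks, so that
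\begin{equation}\label{eq.blocks}
\Phi=\begin{bmatrix}\Phi_0&\Phi_1&\cdots&\Phi_N\end{bmatrix},\qquad \Phi_n\in\bbC^{M\times M_n},\qquad \Phi\Phi^*=\Phi_0\Phi_0^*+\sum_{n=1}^N\Phi_n\Phi_n^*.
\end{equation}
We regard $\Phi$ as a \textit{completion} of the initial frame $\Phi_0$, and we prescribe the spectrum of $\Phi\Phi^*$ along with that of each $\Phi_n^*\Phi_n$. When $\Phi_1,\dotsc,\Phi_N$ are single vectors, Fickus, Marks and Poteet~\cite{FMP} characterized the feasible spectra by a generalized Schur--Horn theorem. Their tool was the sequence of \textit{eigensteps}~\cite{CFMPS}, that is, the spectra of the partial sums in~\eqref{eq.blocks}, which range over a convex polytope. Eigensteps also describe the set of all solutions. They were used to prove that the unit norm tight frames form a connected set~\cite{CMS}. Moreover, the eigensteps of a random complex frame with given spectrum and lengths are uniformly distributed in their polytope~\cite{NS22}, so such frames can be generated by sampling a convex body~\cite{FS}.

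This approach stops once the new blocks have higher rank, as they do for fusion frames and in Horn's problem on sums of Hermitian matrices. Honeycombs determine the feasible spectra and the volume of the solution set~\cite{KT}, and that set is known to be connected~\cite{Kirwan,NS23}. But we know of no efficient way to turn a random honeycomb into a random solution. For tensors with prescribed marginal spectra, we know of no substitute for honeycombs at all. The following standard terminology covers all of these problems.

\begin{definition}\label{def.spectrum}
Let a compact connected Lie group $K$ act unitarily on $V=\bbC^D$, so that $\fp:=\mathrm{i}\operatorname{Lie}(K)$ acts by Hermitian operators. Fix a $K$-invariant inner product on $\fp$, a maximal torus $T$, and a closed Weyl chamber $\fa_+$ in $\fa:=\mathrm{i}\operatorname{Lie}(T)$. The \textit{moment map} $\mu:V\to\fp$ is defined by $\ip{\mu(v)}{Y}=\ip{v}{Yv}$ for all $Y\in\fp$. The \textit{spectrum} $\lambda(v)$ is the unique point of $\fa_+$ conjugate to $\mu(v)$. A function on the unit sphere $\bbS$ of $V$ is \textit{invariant} if it is unchanged by $K$ and by unimodular scalars. We write $\sigma$ for the uniform probability measure on $\bbS$.
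\end{definition}

For~\eqref{eq.blocks}, let $K=U(M)\times\prod_nU(M_n)$ act by left and right multiplication. Up to signs and ordering, $\lambda(\Phi)$ lists the eigenvalues of $\Phi\Phi^*$ and of every $\Phi_n^*\Phi_n$. For $U(a)\times U(b)\times U(c)$ acting on $\bbC^a\otimes\bbC^b\otimes\bbC^c$, the spectrum lists the eigenvalues of the three reduced density matrices. In general, Kirwan~\cite{Kirwan,KirwanIII} proved that $\lambda(\bbS)$ is a convex polytope and that the level sets of $\lambda$ are connected. Our first main result says that these level sets are as well connected as convex bodies are.

\begin{theorem}\label{thm.main1}
In the setting of Definition~\ref{def.spectrum}, let $F:\fa_+\to\bbR$ be continuous and convex, and let $\nu_F$ be the probability measure on $\bbS$ proportional to $e^{-F(\lambda(v))}\,d\sigma(v)$. Then every invariant $C^1$ function $\varphi:\bbS\to\bbR$ satisfies
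\begin{equation}\label{eq.main}
\Var_{\nu_F}(\varphi)\leq240\int\norm{\nabla\varphi}^2\,d\nu_F.
\end{equation}
\end{theorem}

The constant does not depend on the dimension, the group, the representation or $F$, and $F$ need not be a symmetric function of the eigenvalues. Thus~\eqref{eq.main} passes to every weak limit of such measures, and taking $F(\lambda)=\beta\norm{\lambda-\lambda_0}^2$ with $\beta\to\infty$ gives the same inequality when the spectrum is prescribed exactly. For instance, suppose that $K$ contains the unimodular scalars, and that $\theta$ is a central regular value of $\mu$ whose level set lies in $\bbS$. Then the first nonzero eigenvalue of the Laplacian on the symplectic quotient $\mu^{-1}(\theta)/K$ is at least $1/240$.

Theorem~\ref{thm.main1} is optimal apart from the value $240$. Indeed, for $K=U(1)^D$ with $D\geq2$, a linear $F$ can concentrate $\nu_F$ on the first two coordinates, and then $\varphi(v)=|v_1|^2$ shows that no constant below $1/8$ will do. For this group, $\lambda(v)=(|v_1|^2,\dotsc,|v_D|^2)$, and the theorem gives a version of~\eqref{eq.PW} for log-concave measures on the simplex with its Fisher metric.

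Our second main result extends the theorem of Dyer, Frieze and Kannan~\cite{DFK} to this setting. We use exact real arithmetic and count function evaluations. Apart from one such evaluation, each step of our algorithms only draws a uniform point of a spherical cap and tosses coins.

\begin{theorem}\label{thm.main2}
In the setting of Definition~\ref{def.spectrum}, let $\mu$ be $L$-Lipschitz on $\bbS$, let $C\subseteq\fa$ be a closed convex set that meets $\lambda(\bbS)$, and let $0<\delta\leq L$ and $0<\varepsilon<1$. Put
\begin{equation*}
\Omega:=\{v\in\bbS:\dist(\lambda(v),C)\leq\delta\}.
\end{equation*}
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item A random point whose law is within $\varepsilon$, in total variation, of the uniform law on $\Omega$ can be generated with $O\bigl(D^5(L/\delta)^3\log^2(2/\varepsilon)\bigr)$ evaluations of $\dist(\lambda(\cdot),C)$.
\item With probability at least $3/4$, the volume $\sigma(\Omega)$ can be estimated to within a factor $1\pm\varepsilon$ using a number of such evaluations that is polynomial in $D$, $L/\delta$ and $1/\varepsilon$.
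\end{enumerate}
\end{theorem}

With Frobenius norms we may take $L=3$ for frame completions and $L=4$ for tensors of order three. The set $C$ may be a single point, even one on the boundary of $\lambda(\bbS)$ or one with repeated eigenvalues. Since $\sigma(\Omega)$ can be exponentially small in $D$, rejection sampling from $\sigma$ gives neither conclusion.

We now compare these results with the literature. Scaling algorithms~\cite{BFGOWW,Franks} find one point with approximately the desired spectrum, in time polynomial in $1/\delta$, and they have recently been extended to convex optimization over moment polytopes~\cite{DSW}. They do not control the law of their output. The distribution of $\lambda$ is log-concave~\cite{KK,Okounkov} and can be computed exactly~\cite{CDKW}, though no polynomial bound is known for that computation. Toric degenerations~\cite{HK} provide abstract analogues of eigensteps, but without metric estimates. Concentration of measure for random frames is studied in~\cite{BKN}. To our knowledge, no uniform spectral gap was known even for spaces of unit norm tight frames, and no polynomial-time sampler was known for fusion frames or Horn's problem.

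The closest analytic results are the Sobolev inequalities of Guo, Phong, Song and Sturm~\cite{GPSS}, which hold for K\"ahler metrics without curvature assumptions. Their constants depend on the dimension, on a background geometry, and on a bound for the volume form. From that work and from Gromov~\cite{Gromov} we take the idea of solving an auxiliary complex Monge--Amp\`ere equation. In a different way, Klartag~\cite{Klartag} used toric K\"ahler geometry to prove Poincar\'e inequalities on convex sets. Our main new step is to compare two solutions of the Monge--Amp\`ere equation through a reverse triangle inequality, which is what removes the dimension. The method is complex-analytic, and we make no claim about real frames.

\section{Bounding the spectral gap: Proving Theorem~\ref{thm.main1}}

The proof has three parts. We first show that a reverse triangle inequality for K\"ahler potentials implies a spectral gap. We then verify this inequality on certain symplectic quotients. Finally, we obtain every $\nu_F$ as a limit of the volume measures of such quotients.

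Let $(\calM,\omega)$ be a compact connected K\"ahler orbifold of complex dimension $m$, and let $\nu$ be its normalized volume. We write $dd^c=\frac{\mathrm{i}}2\partial\bar\partial$, so that $dd^c\norm{z}^2$ is the Euclidean K\"ahler form. A \textit{potential} is a smooth function $\psi$ on $\calM$ with $\omega+dd^c\psi>0$ and $\max\psi=0$. Its \textit{density} is $(\omega+dd^c\psi)^m/\omega^m$. Yau's theorem~\cite{Yau}, which holds for orbifolds~\cite{Faulk}, states that every smooth $f>0$ with $\int f\,d\nu=1$ is the density of a potential. The trace of $dd^c\psi$ with respect to $\omega$ is $\frac14\Delta\psi$, where $\Delta$ is the Riemannian Laplacian. Since $\log\det(I+B)\leq\operatorname{Tr}B$ for Hermitian $B>-I$, a potential with density $f$ satisfies
\begin{equation}\label{eq.laplace}
\Delta\psi\geq4\log f.
\end{equation}

\begin{definition}\label{def.reverse}
For $\tau>0$, we say that $\calM$ satisfies the \textit{reverse triangle inequality with constant $\tau$} if $\max(3\psi_1+\psi_2)\geq-\tau$ for all potentials $\psi_1$ and $\psi_2$.
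\end{definition}

This condition concerns the value of $\psi_2$ at a single point. Because we are free to choose $\psi_1$, it in fact controls $\psi_2$ on a large set.

\begin{lemma}\label{lem.tail}
Suppose that $\calM$ satisfies the reverse triangle inequality with constant $\tau$. If $\psi$ is a potential with density $f$, then $\nu(\psi\geq-\tau)\geq(\min f)^{1/3}$.
\end{lemma}

\begin{proof}
The closed set $B:=\{\psi\geq-\tau\}$ has positive measure. Given $0<\gamma<1/\nu(B)$, choose a smooth probability density $f_1>0$ with $f_1\geq\gamma$ on $B$, and let $\psi_1$ be its potential. Let $x$ maximize $3\psi_1+\psi$. Since $\psi_1\leq0$, Definition~\ref{def.reverse} gives $x\in B$. In an orbifold chart at $x$ we have $dd^c(3\psi_1+\psi)\leq0$ at $x$, that is,
\begin{equation*}
\tfrac34(\omega+dd^c\psi_1)+\tfrac14(\omega+dd^c\psi)\leq\omega.
\end{equation*}
On positive definite matrices, the logarithm of the determinant is increasing and concave. Hence $f_1(x)^3f(x)\leq1$, and so $\gamma^3\min f\leq1$. Now let $\gamma$ increase to $1/\nu(B)$.
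\end{proof}

Next we choose a density that is slightly larger than one on a given set. By~\eqref{eq.laplace} its potential has positive Laplacian there, while Lemma~\ref{lem.tail} keeps that potential from being very negative. This bounds the capacity of the set from below, and Maz'ya's truncation argument~\cite{Mazya} turns the bound into a spectral gap.

\begin{lemma}\label{lem.gap}
If $\calM$ satisfies the reverse triangle inequality with constant $\tau$, then $\Var_\nu(\varphi)\leq106\,\tau\int\norm{\nabla\varphi}^2\,d\nu$ for every Lipschitz function $\varphi$ on $\calM$.
\end{lemma}

\begin{proof}
Let $A\subseteq S$ be closed sets with $\nu(S)\leq\frac12$, and let $u$ be a Lipschitz function that equals $1$ on $A$ and vanishes off $S$. We claim that
\begin{equation}\label{eq.capacity}
\nu(A)\leq c_0\,\tau\int\norm{\nabla u}^2\,d\nu,\qquad c_0:=\frac{e}{2\log(7/6)}.
\end{equation}
We may assume $\nu(A)>0$. Choose smooth functions $a,b:\calM\to[0,1]$ such that $a=1$ on $A$, $b=0$ on $S$, $\int a\,d\nu\leq2\nu(A)$ and $\int b\,d\nu\geq\frac13$. Define
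\begin{equation*}
f:=1+\frac16\Biggl(a-\frac{\int a\,d\nu}{\int b\,d\nu}\,b\Biggr).
\end{equation*}
Then $\int f\,d\nu=1$, $f=\frac76$ on $A$, $f\geq1$ on $S$, and $f\geq1-\nu(A)\geq\frac12$ everywhere. Let $\psi$ be the potential of $f$. Since $(1-s)^{1/3}\geq1-s/2$ for $0\leq s\leq\frac12$, Lemma~\ref{lem.tail} shows that $\psi\geq-\tau$ on a subset of $A$ of measure at least $\nu(A)/2$. By~\eqref{eq.laplace}, we have $\Delta\psi\geq0$ on $S$ and $\Delta\psi\geq4\log\frac76$ on $A$. Therefore
\begin{equation*}
\int u^2e^{\psi/\tau}\Delta\psi\,d\nu\geq\frac{\nu(A)}2\cdot\frac1e\cdot4\log\frac76=\frac{\nu(A)}{c_0}.
\end{equation*}
On the other hand, integrating by parts and completing the square gives
\begin{equation*}
\int u^2e^{\psi/\tau}\Delta\psi\,d\nu
=-\int e^{\psi/\tau}\Bigl(2u\ip{\nabla u}{\nabla\psi}+\frac{u^2}{\tau}\norm{\nabla\psi}^2\Bigr)\,d\nu
\leq\tau\int e^{\psi/\tau}\norm{\nabla u}^2\,d\nu.
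\end{equation*}
Since $\psi\leq0$, this proves~\eqref{eq.capacity}.

Now subtract a constant from $\varphi$ so that $0$ is a median. For each integer $k$, apply~\eqref{eq.capacity} to $A=\{\varphi\geq2^{k+1}\}$, $S=\{\varphi\geq2^k\}$ and $u=\min\{(2^{-k}\varphi-1)^+,1\}$. Summing over $k$ gives
\begin{equation*}
\int(\varphi^+)^2\,d\nu
\leq12\sum_k4^k\nu(\varphi\geq2^{k+1})
\leq12c_0\tau\sum_k\int_{\{2^k<\varphi<2^{k+1}\}}\norm{\nabla\varphi}^2\,d\nu
\leq12c_0\tau\int_{\{\varphi>0\}}\norm{\nabla\varphi}^2\,d\nu.
\end{equation*}
Adding the same inequality for $-\varphi$ finishes the proof, since $12c_0<106$.
\end{proof}

We turn to the quotients on which Lemma~\ref{lem.gap} will be used. Quotients of vector spaces would suffice for tight frames. For general spectra and weights we also need quotients of cones that are swept out by a vector space.

\begin{definition}\label{def.quotient}
Let a compact connected Lie group $H$ act unitarily on a finite-dimensional Hermitian space $W$, with image containing the unimodular scalars. Let $X\subseteq W$ be an irreducible closed algebraic cone of the form $X=HE$, where $E$ is a complex linear subspace. Let $\theta:\mathrm{i}\operatorname{Lie}(H)\to\bbR$ be a rational multiple of the differential of a character, and put
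\begin{equation*}
Z:=\{z\in X:\ip{z}{Yz}=\theta(Y)\text{ for all }Y\in\mathrm{i}\operatorname{Lie}(H)\}.
\end{equation*}
Suppose that $Z$ is nonempty and consists of smooth points of $X$ with finite stabilizers in $H$. Since some $Y$ acts as the identity, $\norm{z}^2$ has a constant value $R>0$ on $Z$. We call $\calM:=Z/H$ a \textit{linear quotient of size $R$}.
\end{definition}

We use three standard facts about such quotients; see~\cite{HKLR,King,Kirwan}.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The set $X^s:=H^{\bbC}Z$ is Zariski open in $X$. Each of its points is uniquely of the form $e^Yz$ with $Y\in\mathrm{i}\operatorname{Lie}(H)$ and $z\in Z$. The space $\calM$ is a compact connected K\"ahler orbifold for which $Z\to\calM$ is a Riemannian submersion, and this projection extends to an $H^{\bbC}$-invariant holomorphic map $q:X^s\to\calM$.
\item The function $p(e^Yz):=2\theta(Y)$ on $X^s$ is smooth and satisfies $dd^cp=q^*\omega$.
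\item Condition the Riemannian volume of $X$ on the moment map of $H$ lying in a neighborhood of $\theta$. As the neighborhood shrinks, this measure converges to a measure on $Z$ whose image in $\calM$ is $\nu$.
\end{enumerate}
Here (i) is the Kempf--Ness description of the quotient, and (ii) is the usual formula for the reduced K\"ahler potential, with the constant $\norm{z}^2=R$ omitted. Fact (iii) is the coarea formula, because the Jacobians at $z$ of the moment map and of the orbit map $H\to Hz$ agree up to a constant.

The next lemma is where the linear structure enters. When $H$ is the circle, it is a form of Pinasco's lower bound~\cite{Pinasco} for the norm of a product of homogeneous polynomials.

\begin{lemma}\label{lem.reverse}
A linear quotient of size $R$ satisfies the reverse triangle inequality with constant $R\log(256/27)$.
\end{lemma}

\begin{proof}
For $z\in Z$, the function $s\mapsto\log\norm{e^{sY}z}^2$ is convex, and its derivative at $0$ is $2\theta(Y)/R$. This gives the first of the following two relations, and the second follows from the definition of $p$:
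\begin{equation}\label{eq.p}
p(y)\leq R\log\bigl(\norm{y}^2/R\bigr),\qquad p(\zeta y)=p(y)+R\log|\zeta|^2,\qquad y\in X^s,\ \zeta\in\bbC\setminus\{0\}.
\end{equation}
Let $\psi_1$ and $\psi_2$ be potentials. By (ii), the functions $U_i:=p+\psi_i\circ q$ are plurisubharmonic on $X^s$, and they too satisfy~\eqref{eq.p}. Since $X=HE$, there are $z_1,z_2\in Z\cap E$ with $\psi_i(q(z_i))=0$, and then $U_i(z_i)=0$. Consider the complex line
\begin{equation*}
y(\zeta):=\tfrac{\sqrt3}2z_1+\tfrac\zeta2z_2,\qquad\zeta\in\bbC.
\end{equation*}
It lies in $E\subseteq X$, and $y(0)\in X^s$, so all but finitely many of its points lie in $X^s$. The subharmonic function $U_1(y(\zeta))$ is bounded above near the exceptional points by~\eqref{eq.p}, so it extends subharmonically across them. Its mean over the circle $|\zeta|=1$ is thus at least $U_1(y(0))=R\log\frac34$. On that circle we also have $U_2(y(\zeta))=U_2(\frac12z_2+\bar\zeta\frac{\sqrt3}2z_1)$, so the same argument shows that the mean of $U_2(y(\zeta))$ is at least $R\log\frac14$.

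The mean of $\norm{y(\zeta)}^2$ is $R$. By~\eqref{eq.p} and Jensen's inequality, the mean of $p(y(\zeta))$ is at most $0$. Hence the function $(3\psi_1+\psi_2)\circ q=3U_1+U_2-4p$ has mean at least $R\log\frac{27}{256}$ over the circle, and its maximum is no smaller.
\end{proof}

It remains to relate $\nu_F$ to linear quotients. A log-concave function is, in the limit, the volume of the slices of a polytope. We attach to $V$ a cone that encodes this polytope, in the manner of symplectic cutting and implosion~\cite{GJS,Lerman}. By using very large weights, we ensure that the cone adds almost nothing to the size of the quotient.

We regard weights of $T$ as points of $\fa$, and rationality refers to the weight lattice. For $\lambda$ in the open chamber $\fa_+^\circ$, let $J(\lambda):=\prod_{\alpha>0}\ip{\lambda}{\alpha^\vee}$, the product being over the positive roots. The function $J$ is log-concave. For $k\geq1$ and a full-dimensional polytope $Q\subset\fa_+^\circ\times\bbR^k$, let $Q_\lambda:=\{t\in\bbR^k:(\lambda,t)\in Q\}$. We call $Q$ \textit{generic} if it is rational and simple, if none of its facets is parallel to $\{0\}\times\bbR^k$, and if the following holds: whenever the projection to $\fa$ of a face of $Q$ meets the affine hull of a set of weights of $V$, these two sets lie in no common affine hyperplane of $\fa$.

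Every full-dimensional polytope in $\fa_+^\circ\times\bbR^k$ can be made generic by an arbitrarily small perturbation. Indeed, the last condition involves finitely many pairs of affine subspaces. It holds for a pair whose direction spaces span $\fa$, and a general translation of $Q$ makes every other pair disjoint.

\begin{lemma}\label{lem.polytope}
Let $Q$ be generic. Put $w(\lambda):=\vol(Q_\lambda)/J(\lambda)$ on $\fa_+^\circ$ and $w:=0$ elsewhere, and suppose that $\int w(\lambda(v))\,d\sigma(v)>0$. Then~\eqref{eq.main} holds, for all invariant $C^1$ functions, with $\nu_F$ replaced by the probability measure proportional to $w(\lambda(v))\,d\sigma(v)$.
\end{lemma}

\begin{proof}
Let $\ell_1\geq0,\dotsc,\ell_r\geq0$ be the facet inequalities of $Q$, where each $\ell_j$ is a rational affine function. Since $Q$ is bounded, we may scale these functions so that $\sum_j\ell_j=1$, and they span all affine functions. By Farkas' lemma, a rational affine function that is strictly positive on $Q$ is a combination of the $\ell_j$ with strictly positive rational coefficients. We apply this to $\ip{\lambda}{\alpha^\vee}$ for each simple root $\alpha$, and we expand the central coordinates of $\lambda$ with arbitrary rational coefficients. Clearing denominators gives a rational number $0<\eta\leq1/200$ and weights $\chi_1,\dotsc,\chi_r\in\fa_+^\circ$ such that
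\begin{equation}\label{eq.chi}
\lambda=\sum_{j=1}^r\eta\,\ell_j(\lambda,t)\,\chi_j,\qquad\forall(\lambda,t)\in\fa\times\bbR^k.
\end{equation}

We first construct the quotient. Let $V_j$ be the irreducible unitary representation of $K$ with lowest weight $-\chi_j$, and let $e_j$ be a unit vector of that weight. Put
\begin{equation*}
W:=V\oplus V_1\oplus\dotsb\oplus V_r,\qquad E_0:=\operatorname{span}\{e_1,\dotsc,e_r\},\qquad X_0:=KE_0,\qquad X:=V\times X_0=K(V\oplus E_0).
\end{equation*}
The subspace $E_0$ is stable under a Borel subgroup of $K^{\bbC}$, so $X_0$ is an irreducible closed algebraic cone. The orbit of each line $\bbC e_j$ is a copy of $K/T$, so $X_0\setminus\{0\}$ is smooth, being the bundle $K\times_T(E_0\setminus\{0\})$. At $z=\sum_jz_je_j$ we write $x_j:=|z_j|^2$; the moment map of $K$ there equals $-\sum_jx_j\chi_j$.

Let $T'\subseteq U(1)^r$ be the torus whose Lie algebra corresponds to those $s\in\bbR^r$ for which $\sum_js_j\ell_j$ is constant. It acts by scalars on $V_1,\dotsc,V_r$. Let $U(1)$ act by scalars on $V$, and define
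\begin{equation*}
H:=K\times U(1)\times T',\qquad\theta(Y,s_0,s):=s_0+\eta\sum_js_j\ell_j.
\end{equation*}
The image of $H$ contains the scalars of $W$ because $\sum_j\ell_j=1$. For $z\in E_0$, the equations coming from $T'$ say that $(x_j)_j=(\eta\ell_j(\lambda,t))_j$ for some $(\lambda,t)$, which must then lie in $Q$. By~\eqref{eq.chi}, the level set $Z$ therefore consists of the $K$-orbits of those $(v,z)\in V\oplus E_0$ for which
\begin{equation}\label{eq.Z}
\norm{v}=1,\qquad\mu(v)=\lambda,\qquad x_j=\eta\ell_j(\lambda,t)\quad(j=1,\dotsc,r)
\end{equation}
for some $(\lambda,t)\in Q$. This set is nonempty by hypothesis. On it we have $\norm{z}^2=\eta$, so it consists of smooth points of $X$, and $R=1+\eta$.

We next check that stabilizers are finite. Suppose that $(Y,s_0,s)$ annihilates a point satisfying~\eqref{eq.Z}. Some $z_j$ is nonzero, so $Y$ preserves the line $\bbC e_j$, and hence $Y\in\fa$. It follows that $s_j=\ip{\chi_j}{Y}$ whenever $x_j\neq0$, and that $\ip{\xi}{Y}=-s_0$ for every weight $\xi$ occurring in $v$. Let $G$ be the face of $Q$ whose relative interior contains $(\lambda,t)$. The $\ell_j$ with $x_j=0$ vanish on $G$. Thus, by~\eqref{eq.chi}, the function $\ip{\cdot}{Y}$ equals the constant $\eta\sum_js_j\ell_j$ on the projection of $G$. That projection contains $\lambda=\mu(v)$, which is a convex combination of the weights occurring in $v$. Genericity now forces $Y=0$. Then $s_0=0$, and $s$ is supported on the facets containing $G$. Their normals are linearly independent since $Q$ is simple, so $s=0$.

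Hence $\calM=Z/H$ is a linear quotient of size $1+\eta$. An invariant function $\varphi$ of $v$ descends to $\calM$. Its gradient there has norm at most $\norm{\nabla\varphi(v)}$, since $Z\to\calM$ is a Riemannian submersion and $(v,z)\mapsto v$ is a contraction. As $106(1+\eta)\log(256/27)<240$, Lemmas~\ref{lem.gap} and~\ref{lem.reverse} give~\eqref{eq.main} for the law of $v$ under the limiting measure in (iii).

Finally, we compute this law. At $z\in E_0\setminus\{0\}$, the tangent space of $X_0$ is the orthogonal sum of $E_0$ and the complex lines through the vectors $Y_\alpha z$, where $Y_\alpha$ is a root vector of the positive root $\alpha$. Moreover, $\norm{Y_\alpha z}^2$ is a constant multiple of $\sum_jx_j\ip{\chi_j}{\alpha^\vee}$. So, in the coordinates $(g,z)\in K\times E_0$, the volume of $X_0$ is proportional to $J(\sum_jx_j\chi_j)\,dg\,dz$. The measure $dz$ projects to a multiple of Lebesgue measure in $x$. Meanwhile, Weyl's integration formula expresses Lebesgue measure on $\fp$ as a multiple of $J(\lambda)^2\,dg\,d\lambda$.

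Write $x_j=\eta\ell_j(\lambda,t)+c_j$, where $c$ ranges over a complement to the direction space of the image of $(\ell_j)_j$. By~\eqref{eq.chi}, we can choose this complement so that $\sum_jc_j\chi_j=0$ on it. Then $c$ is an affine coordinate for the moment map of $T'$, and it vanishes on $Z$. By the previous paragraph, the image of the volume of $X_0$ under $(-\mu,c)$ has a density. At a point $(\xi,c)$ with $\xi$ conjugate to $\lambda$, this density is proportional to
\begin{equation*}
\frac1{J(\lambda)}\vol\{t\in\bbR^k:\eta\ell_j(\lambda,t)+c_j\geq0\text{ for all }j\}.
\end{equation*}
For $c$ near $0$ this is a continuous function of $(\xi,c)$, because no facet of $Q$ is parallel to $\{0\}\times\bbR^k$ and $Q$ stays away from the walls of the chamber. At $c=0$ it equals $w(\lambda)$. In (iii) we condition the product volume on $V\times X_0$ on $\norm{v}=1$, $c=0$ and $\xi=\mu(v)$. The law of $v$ is therefore proportional to $w(\lambda(v))\,d\sigma(v)$.
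\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main1}]
First assume that $\lambda(v)\in\fa_+^\circ$ for $\sigma$-almost every $v$. The function $\widetilde F:=F-\log J$ is convex on $\fa_+^\circ$. For a convex body $B\subset\fa_+^\circ$ and a positive integer $k>\max_B\widetilde F$, the set
\begin{equation*}
\bigl\{(\lambda,t)\in B\times\bbR^k:0\leq t_i\leq1-\widetilde F(\lambda)/k\text{ for }i=1,\dotsc,k\bigr\}
\end{equation*}
is a convex body whose slice at $\lambda\in B$ has volume $(1-\widetilde F(\lambda)/k)^k\leq e^{-\widetilde F(\lambda)}$. Approximate it from the inside by generic polytopes, let $k\to\infty$, and let $B$ exhaust $\fa_+^\circ$. A diagonal sequence gives weights $w_n$ as in Lemma~\ref{lem.polytope} with $w_n\leq e^{-F}$ and $w_n\to e^{-F}$ pointwise on $\fa_+^\circ$. Dominated convergence then gives~\eqref{eq.main}.

In general, let $V'$ be an irreducible representation whose highest weight lies in $\fa_+^\circ$. Let $K\times U(1)$ act on $V\oplus V'$, with the circle acting by scalars on $V'$ only. The new coordinate of the spectrum is $s=\norm{v'}^2$. The function $J(\lambda)^2$ is a real polynomial on $V\oplus V'$ that is nonzero at a highest weight vector of $V'$, so the previous case applies to this representation. We apply it to the convex function $F(\lambda)+\beta s$, and to the function $\varphi(v/\norm{v})$ multiplied by a smooth cutoff in $\norm{v}$ that vanishes near $0$ and equals one near $1$. As $\beta\to\infty$, the measures converge weakly to $\nu_F$ on $\bbS\times\{0\}$, which gives~\eqref{eq.main}.
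\end{proof}

We conclude this section by justifying the eigenvalue bound stated after Theorem~\ref{thm.main1}. For a central regular value $\theta$, take $F(\lambda)=\beta\norm{\lambda-\theta}^2$. By the coarea formula, as in (iii), the limit of $\nu_F$ as $\beta\to\infty$ projects to the normalized volume of $\mu^{-1}(\theta)/K$. A smooth function on this quotient extends to an invariant function on $\bbS$ whose normal derivative along $\mu^{-1}(\theta)$ vanishes. For that extension, the limit of~\eqref{eq.main} is the claimed bound.

\section{Generating random completions: Proving Theorem~\ref{thm.main2}}

In this section we use Theorem~\ref{thm.main1} to analyze a Metropolis walk on the sphere. Distances on $\bbS$ are geodesic, and in particular less than $4$. Let $F$ be as in Theorem~\ref{thm.main1}, and suppose that $f:=F\circ\lambda$ is $\kappa$-Lipschitz on $\bbS$, where $\kappa\geq1$. The walk starts at a point with law $\sigma$. From a point $v$, it stays put with probability $\frac12$. Otherwise it draws a uniform point $u$ of the cap of radius $1/\kappa$ about $v$, and moves there with probability $\min\{1,e^{f(v)-f(u)}\}$. Theorem~\ref{thm.main1} only concerns invariant functions, but this is enough, since the law of the walk is invariant at every step.

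\begin{lemma}\label{lem.walk}
After $O\bigl(D^2\kappa^2(\kappa+\log(1/\varepsilon))\bigr)$ steps, the law of this walk is within $\varepsilon$ of $\nu_F$ in total variation.
\end{lemma}

\begin{proof}
The transition operator $P$ is self-adjoint and positive semidefinite on $L^2(\nu_F)$, and it preserves the subspace of invariant functions. Let $\varphi$ belong to that subspace. Put $h:=1/\kappa$, let $B(v)$ be the cap of radius $h$ about $v$, let $b:=\sigma(B(v))$, and define
\begin{equation*}
A(v):=\frac1b\int_{B(v)}|\varphi(u)-\varphi(v)|^2\,d\sigma(u).
\end{equation*}
Every proposal is accepted with probability at least $1/e$, so
\begin{equation}\label{eq.dirichlet}
\ip{\varphi}{(I-P)\varphi}\geq\frac1{4e}\int A\,d\nu_F.
\end{equation}

To compare this with~\eqref{eq.main}, we smooth $\varphi$ with the kernel $\rho(u,v):=c\,(h-\dist(u,v))^+$, where $c$ is chosen so that $\int\rho(u,v)\,d\sigma(u)=1$. A cap of radius $s\leq h$ has measure at least $(s/h)^{2D-1}b$, and integrating over $s$ gives $c\leq2D/(hb)$. The function $\bar\varphi(v):=\int\rho(u,v)\varphi(u)\,d\sigma(u)$ is invariant and $C^1$, and
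\begin{equation*}
\bar\varphi(v)-\varphi(v)=\int\rho(u,v)\bigl(\varphi(u)-\varphi(v)\bigr)\,d\sigma(u),\qquad
\nabla\bar\varphi(v)=\int\nabla_v\rho(u,v)\bigl(\varphi(u)-\varphi(v)\bigr)\,d\sigma(u).
\end{equation*}
By the Cauchy--Schwarz inequality, $|\bar\varphi-\varphi|^2\leq4D^2A$ and $\norm{\nabla\bar\varphi}^2\leq4D^2\kappa^2A$. Applying Theorem~\ref{thm.main1} to $\bar\varphi$ gives
\begin{equation*}
\Var_{\nu_F}(\varphi)\leq2\int|\varphi-\bar\varphi|^2\,d\nu_F+2\Var_{\nu_F}(\bar\varphi)\leq1928\,D^2\kappa^2\int A\,d\nu_F.
\end{equation*}
In view of~\eqref{eq.dirichlet}, $P$ has spectral gap at least $\gamma:=1/(21000D^2\kappa^2)$ on invariant functions. The initial density $g:=d\sigma/d\nu_F$ is invariant and at most $e^{4\kappa}$, so $\norm{g-1}_{L^2(\nu_F)}\leq e^{2\kappa}$. After $n$ steps, the total variation distance is thus at most $\norm{P^n(g-1)}_{L^2(\nu_F)}\leq e^{2\kappa-\gamma n}$.
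\end{proof}

To pass from a Lipschitz weight to the set $\Omega$, we use one more known result, which goes back to Okounkov~\cite{Okounkov}. It states that the law of $\lambda$ under $\sigma$, the Duistermaat--Heckman measure, is the image of the uniform measure on a convex body of dimension $D-1$ under an affine map. The body is constructed for general $K$ in~\cite{KK} from the multiplicities of irreducible representations; see~\cite{CDKW} for the relation between these multiplicities and the law of $\lambda$. Our algorithm does not need access to this body.

\begin{proof}[Proof of Theorem~\ref{thm.main2}]
Let $a(s):=\sigma\{v:\dist(\lambda(v),C)\leq s\}$, so that $a(\delta)=\sigma(\Omega)$. The convex body just described contains a point that is mapped into $C$. Shrinking the body toward that point by the factor $\delta/s$ shows that
\begin{equation*}
a(s)\leq(s/\delta)^Da(\delta)\leq e^{D(s-\delta)/\delta}a(\delta),\qquad\forall s\geq\delta.
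\end{equation*}
Let $\beta:=2D/\delta$ and $F(\lambda):=\beta(\dist(\lambda,C)-\delta)^+$. This function is convex. Passing from $\mu$ to $\lambda$ does not increase distances, so $f=F\circ\lambda$ is $\kappa$-Lipschitz with $\kappa:=2DL/\delta$. Moreover,
\begin{equation*}
\int e^{-f}\,d\sigma=\int_\delta^\infty\beta e^{-\beta(s-\delta)}a(s)\,ds\leq2a(\delta).
\end{equation*}
Since $f$ vanishes on $\Omega$, it follows that $\nu_F(\Omega)\geq\frac12$, and that $\nu_F$ conditioned on $\Omega$ is uniform.

For (a), run $n:=\lceil\log_2(2/\varepsilon)\rceil$ independent copies of the walk, each to accuracy $\varepsilon/(2n)$. Output the first endpoint that lies in $\Omega$, or the last endpoint if none does. With exact samples from $\nu_F$, this would fail to find a point of $\Omega$ with probability at most $\varepsilon/2$, and would otherwise give a uniform one. The total error is therefore at most $\varepsilon$. By Lemma~\ref{lem.walk}, the cost is $O(D^2\kappa^3\log^2(2/\varepsilon))$, as claimed.

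For (b), we use a telescoping product, as in~\cite{DFK}. Let $k:=\lceil4\kappa\rceil$, so that $0\leq f\leq k$. Then
\begin{equation*}
\sigma(\Omega)=\nu_F(\Omega)\int e^{-f}\,d\sigma=\nu_F(\Omega)\prod_{j=0}^{k-1}\int e^{-f/k}\,d\nu_{jF/k}.
\end{equation*}
Each of these $k+1$ factors is at least $1/e$ and is the mean of a function with values in $[0,1]$. By Hoeffding's inequality, $O(k^2\varepsilon^{-2}\log k)$ exact samples per factor estimate all of them to relative error $\varepsilon/(2k+2)$, with probability at least $7/8$. The product then has relative error at most $\varepsilon$. Lemma~\ref{lem.walk} applies to every $\nu_{jF/k}$, so at polynomial cost we can generate these samples with a combined total variation error of at most $1/8$.
\end{proof}

We illustrate Theorem~\ref{thm.main2} with two problems to which eigensteps do not apply.

\begin{example}
A \textit{tight fusion frame} with dimensions $M_n$ and weights $w_n>0$ is a family of orthogonal projections $P_n$ of rank $M_n$ such that $\sum_nw_nP_n$ is a multiple of the identity. Scale the weights so that $\sum_nw_nM_n=1$, and write $w_nP_n=\Phi_n\Phi_n^*$. The conditions become $\Phi_n^*\Phi_n=w_nI$ and $\Phi\Phi^*=I/M$, which prescribe a single value of $\lambda(\Phi)$. Whenever such a frame exists, Theorem~\ref{thm.main2}(a) generates a nearly uniform matrix among those that meet these conditions to within $\delta$. Its cost is polynomial in $M$, $\sum_nM_n$ and $1/\delta$. Changing only the target point $C$ gives random completions of an initial frame with any given spectrum, and random solutions of any feasible instance of Horn's problem for positive semidefinite matrices.
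\end{example}

\begin{example}
Let $v$ be a uniformly random unit vector in $\bbC^n\otimes\bbC^n\otimes\bbC^n$, so that $D=n^3$. Let $g$ be the joint density of the eigenvalues of its three reduced density matrices, on the affine hull of $\lambda(\bbS)$. This density governs the leading asymptotics of the Kronecker coefficients~\cite{CDKW}. Suppose that $\lambda_0\in\lambda(\bbS)$ has distance at least $r\in(0,1]$ from the relative boundary. By Brunn's theorem applied to the convex body above, $g^{1/D}$ is concave on $\lambda(\bbS)$. Hence, for $\delta<r$,
\begin{equation*}
(1-\delta/r)^D\leq g(\lambda)/g(\lambda_0)\leq(1+\delta/r)^D\qquad\text{whenever }\norm{\lambda-\lambda_0}\leq\delta.
\end{equation*}
Apply Theorem~\ref{thm.main2}(b) with $C=\{\lambda_0\}$ and $\delta=\varepsilon r/D$, and divide by the volume of a ball of radius $\delta$ in the affine hull. This estimates $g(\lambda_0)$ to within a factor $1\pm O(\varepsilon)$, at a cost polynomial in $n$, $1/r$ and $1/\varepsilon$.
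\end{example}

We conclude with the limits of these algorithms. In both examples, one evaluation of $\lambda$ is an eigenvalue computation for matrices of polynomial size, so our counts of evaluations give polynomial running times. We have not tried to optimize the exponents. The dependence on the tolerance is polynomial in $1/\delta$, and we do not know whether it can be made polynomial in $\log(1/\delta)$. Theorem~\ref{thm.main1} itself loses nothing as $\delta\to0$. The loss occurs in Lemma~\ref{lem.walk}, where the walk takes equally short steps in all directions.

\end{document}
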